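\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\fq{\mathbb{F}_q}
\def\fqm{\mathbb{F}_{q^m}}
\def\qlb{\overline{\mathbb{Q}}_\ell}
\def\HH{\mathbf{H}}
\def\KK{\mathbf{K}}
\def\EE{\mathbf{E}}
\def\cc{\mathbf{c}}
\def\zz{\mathbf{z}}
\def\jj{\mathbf{j}}
\def\oo{\mathbf{o}}
\def\R{\mathcal{R}}
\def\B{\mathcal{B}}
\def\cS{\mathcal{S}}
\def\cW{\mathcal{W}}
\def\cC{\mathcal{C}}
\def\Sym{\mathfrak{S}}
\def\Fr{\mathrm{Fr}}
\def\rk{\operatorname{rk}}
\def\ex{\operatorname{ex}}
\def\ind{\operatorname{ind}}
\def\Aut{\operatorname{Aut}}
\def\Hom{\operatorname{Hom}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\title[Harder-Narasimhan strata and tame local systems]{Harder-Narasimhan strata and the number of tame local systems on a curve}
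\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Deligne's conjecture on the number of $\ell$-adic local systems on a curve over $\fq$, in every rank and for every tame local monodromy: the number of irreducible local systems fixed by the $m$th power of Frobenius has the form $\sum_i a_i\beta_i^m$, with integers $a_i$ and Weil numbers $\beta_i$. We deduce this from a counting formula in the Hall algebra with tame level structure. The multiplicity of a given type in the space of functions on a large finite union of Harder-Narasimhan strata is the number of fixed points of Frobenius on an explicit set, built from local systems and Kirillov-Reshetikhin crystals.
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

Let $X$ be a smooth projective curve over a finite field $\fq$. Functions on the set of vector bundles of all ranks over $X$, possibly with a level structure, form a Hall algebra whose product is the formation of Eisenstein series \cite{Kap}. This algebra can be cut into pieces in two ways. One may sort bundles by their Harder-Narasimhan type, or sort functions by their place in the spectral decomposition. Schiffmann began to compare the two in \cite{S1}, where he showed that the characteristic functions of the Harder-Narasimhan strata lie in the spherical subalgebra. He later used such truncations to count indecomposable bundles \cite{S2}. The basic numerical question about the whole algebra is how many cuspidal generators it has (see \cite{S3}). By the Langlands correspondence \cite{L2}, this amounts to counting the irreducible $\ell$-adic local systems fixed by Frobenius.

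\vspace{.1in}

Drinfeld \cite{Dr} counted the unramified local systems of rank two. He found that the answer over $\fqm$ looks like the number of points of a variety: it is $\sum_i a_i\beta_i^m$, for integers $a_i$ and Weil numbers $\beta_i$. Kontsevich \cite{Ko} proposed that this is a general phenomenon, and Deligne \cite{D2} stated it as a conjecture for any rank and any prescribed local monodromy. Deligne and Flicker \cite{DF} proved it for principal unipotent monodromy at two or more closed points, and Flicker \cite{Fl} treated one such point in rank two. Yu proved it for unramified local systems of any rank \cite{Y1}, for tame local systems of rank two in odd characteristic \cite{Y2}, and for tame monodromy in general position \cite{Y3}, a case first studied by Arinkin (see \cite{D2}). As far as we know, every ramified case settled in rank at least three carries a hypothesis which removes the Eisenstein series from the trace formula.

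\vspace{.1in}

In this paper we prove the conjecture for all tame local monodromies, with no condition on the rank, the genus, the characteristic or the eigenvalues (Theorem~\ref{T:main}). We also obtain the expected divisibility by the number of points of the Jacobian. The main step is to account exactly for the Eisenstein series supported on a finite union of Harder-Narasimhan strata (Theorem~\ref{T:count}). We do not evaluate the terms of the trace formula. We show that the dimension of the truncated space is an index, which does not change when the intertwining operators are deformed. These operators are $R$-matrices of quantum affine algebras, and we deform them to the crystal limit, where they become monomial. The index is then the number of fixed points of Frobenius on a set, and this is what makes the $a_i$ integers.

\vspace{.1in}

Several ingredients are borrowed. The operator of Section~4 is Arthur's truncation operator written on the spectral side, and Proposition~\ref{P:compare} is a form of the inner product formula for truncated Eisenstein series \cite{A}, \cite{L1}. The splitting of a bundle at a large gap of its polygon is used as in \cite{S1}. Counting the discrete spectrum by winding numbers is the idea of Levinson's theorem in scattering theory; see \cite{SV} for scattering methods in harmonic analysis. The crystal limit of $R$-matrices comes from \cite{KKM}, \cite{Kas}. In the unramified case our lattice point counts replace the sums over trees of \cite{Y1}, and they resemble the polytopes of \cite{Bo}. We do not treat wild ramification, nor Deligne's further predictions relating $\sum_i a_i$ to Euler characteristics.

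\section{Local systems and Lefschetz functions}

\paragraph{\textbf{1.1.}} Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\fq$. Let $S$ be a finite, possibly empty, set of closed points, and let $U=X\setminus S$. A bar denotes base change to $\overline{\mathbb{F}}_q$. We put
$$\gamma=2g-2+|\overline S|.$$
Fix a prime $\ell\nmid q$ and an isomorphism $\qlb\simeq\C$. By a \emph{local system} we mean a tame lisse $\qlb$-sheaf on $\overline U$ with quasi-unipotent local monodromy.

An \emph{eigenvalue} is a pair $c=(s,\xi)$, where $s\in\overline S$ and $\xi$ is a character of finite order of the tame inertia group at $s$. A \emph{local datum} $\R$ consists of a rank $n$ and a partition $\R(c)$ for every eigenvalue $c$, such that $\sum_\xi|\R(s,\xi)|=n$ for each $s$. The Jordan blocks of the local monodromy of a local system $\sigma$ define a local datum $\R_\sigma$. Let $E(\R)$ be the set of isomorphism classes of irreducible $\sigma$ with $\R_\sigma=\R$.

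The Frobenius $\Fr$ permutes eigenvalues (with finite orbits), local data and local systems. A tame local monodromy stable under $\Fr$ is quasi-unipotent, so it is described by an $\Fr$-stable datum. For such a datum we set
$$N(\R,m)=|E(\R)^{\Fr^m}|\qquad(m\geq1).$$
This is finite, by \cite{L2} and the finiteness of cusp forms of given level.

A \emph{Weil number} is an algebraic integer all of whose conjugates have absolute value $q^{w/2}$, for some integer $w\geq0$. A \emph{Lefschetz function} is a function of $m\geq 1$ given by a finite sum $\sum_ia_i\beta_i^m$, with $a_i\in\Z$ and $\beta_i$ Weil numbers.

\begin{theo}\label{T:main}
For every $\Fr$-stable local datum $\R$, the functions $N(\R,m)$ and $N(\R,m)/|Pic^0X(\fqm)|$ are Lefschetz functions.
\end{theo}

\paragraph{\textbf{1.2.}} We need two ways of producing Lefschetz functions. The first is a simple case of the Hadamard quotient theorem.

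\begin{lem}\label{L:div}
Let $f$ be a Lefschetz function and let $h(m)=\beta_0^m\prod_{j=1}^t(\beta_j^m-1)$, where the $\beta_j$ are Weil numbers and $|\beta_j|>1$ for $j\geq1$. If the values of $f/h$ are rational with bounded denominators, then $f/h$ is a Lefschetz function.
\end{lem}

\begin{proof}
Geometric series give $f(m)/h(m)=\sum_\beta a_\beta\beta^m$. Here the $\beta$ are distinct quotients of Weil numbers, $a_\beta\in\Z$ and $\sum|a_\beta\beta|<\infty$. Thus $\sum_mz^mf(m)/h(m)=\sum_\beta a_\beta\beta z/(1-\beta z)$ is meromorphic on $\C$. By E.~Borel's theorem, a power series with integer coefficients which is meromorphic on $\C$ is rational. So only finitely many $a_\beta$ are nonzero, and the corresponding $\beta$ are algebraic integers by Fatou's lemma.
\end{proof}

\begin{lem}\label{L:config}
Let $\mathsf R$ be a finite $\Fr$-stable set of local data. Assume that for each $\R\in\mathsf R$, with an orbit of size $e$, the function $|E(\R)^{\Fr^{em}}|$ is a Lefschetz function relative to $q^e$. Let $Y$ be a finite set with commuting actions of $\Sym_t$ and $\Fr$ and an equivariant map $y\mapsto(\R_1(y),\dots,\R_t(y))\in\mathsf R^t$. Let $Z$ be the set of all $(y,\sigma_1,\dots,\sigma_t)$ with pairwise distinct $\sigma_i\in E(\R_i(y))$. Then $|(Z/\Sym_t)^{\Fr^m}|$ is a Lefschetz function.
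\end{lem}

\begin{proof}
Choose a finite-dimensional super vector space $V=\bigoplus_{\R\in \mathsf R} V_\R$ with an automorphism $\Fr$ sending $V_\R$ to $V_{\Fr\R}$, whose eigenvalues are Weil numbers, such that the supertrace of $\Fr^m$ on $V_\R$ is $|E(\R)^{\Fr^m}|$ whenever $\Fr^m\R=\R$. Define $Z'$ like $Z$, without asking the $\sigma_i$ to be distinct. Then
$$|(Z'/\Sym_t)^{\Fr^m}|=\frac1{t!}\sum_{w\in\Sym_t}|Z'^{\,w\Fr^m}|.$$
Decomposing $w$ into cycles shows that this is the supertrace of $\Fr^m$ on the $\Sym_t$-invariants of $\bigoplus_yV_{\R_1(y)}\otimes\dots\otimes V_{\R_t(y)}$. It is therefore a Lefschetz function. The complement of $Z/\Sym_t$ in $Z'/\Sym_t$ is a disjoint union of sets of the same kind as $Z/\Sym_t$ with smaller $t$, and we conclude by induction.
\end{proof}

\section{Harder-Narasimhan truncations}

\paragraph{\textbf{2.1.}} Fix $n\geq1$ and $d\in\Z$. Let $\B=\B_{n,d}$ be the set of isomorphism classes of vector bundles of rank $n$ and degree $d$ on $X$ with a trivialization over $S$. It is the degree $d$ part of $GL_n(K)\backslash GL_n(\A)/\KK$, where $K=\fq(X)$ and $\KK$ is the principal congruence subgroup of level $S$. Give $x\in\B$ the mass $1/|\Aut x|$ and put $\HH=L^2(\B)$. The finite group $\Gamma=\prod_{s\in S}GL_n(\mathbb F_s)$ acts on $\HH$, where $\mathbb F_s$ is the residue field at $s$.

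The Harder-Narasimhan polygon of $x$ is the smallest concave function $p_x$ on $[0,n]$ such that every subbundle of rank $i$ has degree at most $p_x(i)$. Its \emph{gaps} are the numbers $g_i(x)=2p_x(i)-p_x(i-1)-p_x(i+1)\geq0$, for $0<i<n$.

Let $I$ be a set of indices with $g_i(x)>\max(\gamma,0)$, and let $P=MN_P$ be the corresponding standard parabolic subgroup. By Serre duality the Harder-Narasimhan filtration splits at these indices, and $N_P(\mathcal O_S)$ lies in the image of the automorphism group of the bundle. Hence $x$ is determined by its image $x_M$ in $M(K)N_P(\A)\backslash GL_n(\A)/\KK$, and any function $f$ satisfies
\begin{equation}\label{E:split}
f(x)=f_P(x_M),
\end{equation}
where $f_P$ is the constant term. Fix a divisor of degree one disjoint from $S$. Twisting the subbundle of rank $i\in I$ by it raises $g_i$ by one and preserves the other gaps. Let $x(\jj)$ denote the result of doing so $j_i$ times for each $i$. Up to an overall twist, $\bigsqcup_d\B_{n,d}$ is a finite disjoint union of \emph{cones} $\{x(\jj)\;|\;\jj\in\mathbb N^I\}$.

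For a positive integer $T$ we put
$$p(i)=\frac{id}{n}+Ti(n-i).$$
Let $\HH^{\leq T}\subset\HH$ be the finite-dimensional space of functions supported on the strata with $p_x(i)\leq p(i)$ for all integers $i$. Let $P_T$ be the orthogonal projection onto it.

\vspace{.1in}

\paragraph{\textbf{2.2.}} Green's classification attaches an irreducible representation $\tau_\R$ of $\Gamma$ to each $\Fr$-stable local datum $\R$ of rank $n$. We normalize it as in \cite{Mac}: orbits of eigenvalues correspond to cuspidal representations as in the local Langlands correspondence of level zero, and one-row partitions give the generic representations. Let $D(\R,T,m)$ be the multiplicity of $\tau_\R$ in $\HH^{\leq T}$, both being formed for the curve $X\otimes\fqm$.

\begin{prop}\label{P:geom}
For fixed $\R$, $d$ and $T$, the function $D(\R,T,m)$ is a Lefschetz function.
\end{prop}

\begin{proof}
Let $\mathbf G$ be the Weil restriction of $GL_n$ from $S$ to $\fq$. On a maximal torus of $\overline{\mathbf G}$ take the Kummer sheaf $\mathcal L$ in which each $c$ appears $|\R(c)|$ times. Its parabolic induction carries an action of $W=\prod_c\Sym_{|\R(c)|}$. Let $\mathcal K$ be the multiplicity complex of the representation $\psi$ of $W$ labelled by the transposes of the $\R(c)$. Let $\phi$ be the permutation of coordinates which maps the block of $c$ increasingly onto that of $\Fr (c)$. It gives $\mathcal K$ a Weil structure. By \cite{Lu}, \cite{Sho}, the trace function of $\Fr^m$ is the combination of Deligne-Lusztig characters
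$$\frac1{|W|}\sum_{w\in W}\mathrm{tr}(w\phi^m,\psi)\,R_{w\phi^m}(\mathcal L).$$
By \cite{LS} this is the character $\chi_m$ of $\tau_\R$ over $\fqm$, up to a sign. That sign compares the actions of $\Fr^m$ on the cocharacters of two tori, through their determinants, so it has the form $(\pm1)^m$.

Now $D(\R,T,m)=\sum_{\mathcal E}|\Aut\mathcal E|^{-1}\sum_{a\in\Aut\mathcal E}\chi_m(a|_S)$, where $\mathcal E$ runs over the bundles on $X\otimes \fqm$ with polygon below $p$. The stack of pairs $(\mathcal E,a)$ is the quotient of a scheme of finite type over $\fq$ by some $GL_h$. By the Grothendieck trace formula and \cite{D1}, the product $|GL_h(\fqm)|\,D(\R,T,m)$ is a Lefschetz function. Since $D(\R,T,m)$ is an integer, Lemma~\ref{L:div} applies.
\end{proof}

\section{The counting formula}

\paragraph{\textbf{3.1.}} A \emph{label} is a pair $(k,a)$ of positive integers with $ka\leq n$. Let $W^{k,a}(t)$ be the Kirillov-Reshetikhin module of $U_v(\widehat{\mathfrak{sl}}_{n+1})$ with spectral parameter $t$. As a $U_v(\mathfrak{gl}_{n+1})$-module it is irreducible, with highest weight the rectangle $(a^k)$. Its crystal is the set of semistandard tableaux of that shape. Let
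$$\check R(z):W(t)\otimes W'(t')\to W'(t')\otimes W(t),\qquad z=t'/t,$$
be the $R$-matrix, normalized to preserve the product of the highest weight vectors. We centre the spectral parameters so that $\check R(z)$ is unitary for $|z|=1$ and $0<v<1$. The following facts are found in \cite{KKM}, \cite{Kas}, \cite{DGZ}, \cite{Shi}.

\begin{enumerate}
\item[(R1)] The $\check R$ satisfy the Yang-Baxter equation, $\check R_{W'W}(z^{-1})\check R_{WW'}(z)=1$ and $\check R_{WW}(1)=1$.
\item[(R2)] Let $v_0<1$. In the global bases, $\check R(z)$ is continuous in $v\in[0,v_0]$ and holomorphic in $z$ on a fixed annulus around the unit circle.
\item[(R3)] At $v=0$ it sends $b\otimes b'$ to $\pm z^{H(b\otimes b')}\tilde b'\otimes\tilde b$, where $b\otimes b'\mapsto\tilde b'\otimes\tilde b$ is the isomorphism of $\mathfrak{gl}_{n+1}$-crystals. Here $-H$ is the number of boxes below row $\max(k,k')$ in the highest weight of the component of $b\otimes b'$.
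\end{enumerate}

By (R1), a permutation of tensor factors which preserves the sequence of labels acts as the identity when all parameters equal $1$. So the tensor product of the crystals attached to a multiset $\mathbf m$ of labels is a well-defined crystal $B(\mathbf m)$, independent of the order of the factors. Let $B(\mathbf m)_\nu$ be its set of highest weight elements of weight $\nu$.

Choose an order. For $b\in B(\mathbf m)$ let $\eta_i(b)$ be the sum of the values of $H$ met when the $i$th factor is moved to the front. By (R1), exchanging the factors $i$ and $i+1$, with exponent $H$, has the effect
\begin{equation}\label{E:eta}
(\eta_i,\eta_{i+1})\mapsto(\eta_{i+1}-H,\ \eta_i+H)
\end{equation}
and fixes the other $\eta_j$. Hence $\eta_1(b)+\dots+\eta_i(b)$ depends only on $b$ and on the multiset $\mathbf m'$ of the first $i$ labels. We denote it by $\eta_b(\mathbf m')$.

\vspace{.1in}

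\paragraph{\textbf{3.2.}} A \emph{segment} is a triple $\alpha=(\sigma,k,u)$, where $\sigma$ is an irreducible local system, $k\geq1$ and $u\in\Z$. Its rank is $k\rk\sigma$. We set
$$\langle\alpha,\alpha'\rangle=\gamma\min(k,k')\rk\sigma\rk\sigma'+\begin{cases}1&\text{if }(\sigma,k)=(\sigma',k'),\\0&\text{otherwise.}\end{cases}$$
For a finite set $J$ of segments, let $\mathbf m_c(J)$ be the multiset of labels $(k,a)$, where $(\sigma,k,u)$ runs over $J$ and $a$ over the parts of $\R_\sigma(c)$.

A \emph{state of type $\R$} is a pair $(\Omega,b)$. Here $\Omega$ is a finite set of segments of total rank $n$, and $b=(b_c)_c$ with $b_c\in B(\mathbf m_c(\Omega))_{\R(c)}$. The \emph{degree} of a subset $J\subset\Omega$ is
\begin{equation}\label{E:deg}
\deg J=\sum_{(\sigma,k,u)\in J}u+\sum_{\{\alpha,\alpha'\}\subset J}\langle\alpha,\alpha'\rangle+\sum_c\eta_{b_c}(\mathbf m_c(J)),
\end{equation}
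the second sum being over unordered pairs of distinct segments. Let $\Sigma(\R,T)$ be the set of states of type $\R$ such that
$$\deg\Omega=d,\qquad\deg J\leq p(\rk J)\quad\text{for all }J\subset\Omega.$$
If $\R$ is $\Fr$-stable then $\Fr$ acts on $\Sigma(\R,T)$: it sends $(\sigma,k,u)$ to $(\Fr\sigma,k,u)$ and places $b_c$ at $\Fr(c)$.

\begin{theo}\label{T:count}
Let $\R$ be $\Fr$-stable. There is $T_0$ such that for all $T\geq T_0$ and all $m\geq1$,
$$D(\R,T,m)=|\Sigma(\R,T)^{\Fr^m}|.$$
\end{theo}

\noindent\textit{Proof of Theorem~\ref{T:main}, assuming Theorem~\ref{T:count}.} Write $\R'\prec\R$ if $\R'$ has smaller rank, or if it has the same rank, $\R'\neq\R$, and $\R'(c)\leq\R(c)$ in the dominance order for all $c$. We argue by induction for this order, over all finite base fields at once. Fix $d$ and $T\geq T_0$.

Suppose that a state involves a local system $\sigma$ of rank $n$. Then $\Omega=\{(\sigma,1,u)\}$, and $u$ is determined by $b$ and $d$. The number of choices for $b_c$ is the Kostka number $K_{\R(c),\R_\sigma(c)}$. It vanishes unless $\R_\sigma(c)\leq\R(c)$, and it is $1$ in case of equality. Therefore
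\begin{equation}\label{E:tri}
\Sigma(\R,T)=E(\R)\sqcup\Sigma',
\end{equation}
where the local systems occurring in $\Sigma'$ have data in a finite $\Fr$-stable set $\mathsf R$ of data $\prec\R$.

Consider the states in $\Sigma'$ involving exactly $t$ distinct local systems $\sigma_1,\dots,\sigma_t$. Such a state is described by the $\sigma_i$ and by a datum $y$, consisting of the $\R_{\sigma_i}$, the set of pairs $(k,u)$ attached to each $\sigma_i$, and $b$. The conditions on degrees involve only $y$. They bound each $u$ from above and bound the sum of the $u$, so they leave a finite set of $y$. By Lemma~\ref{L:config} and the induction hypothesis, $|\Sigma'^{\,\Fr^m}|$ is a Lefschetz function. By Proposition~\ref{P:geom}, Theorem~\ref{T:count} and (\ref{E:tri}), so is $N(\R,m)$.

The unramified rank one local systems fixed by $\Fr^m$ form a group dual to $Pic^0X(\fqm)$, which acts on $E(\R)^{\Fr^m}$. Taking determinants shows that the stabilizers are killed by $n$. Hence $n^{2g}N(\R,m)/|Pic^0X(\fqm)|$ is an integer, and Lemma~\ref{L:div} gives the second assertion. \qed

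\vspace{.1in}

\paragraph{\textbf{3.3.}} The rest of the paper proves Theorem~\ref{T:count}. We first dispose of the uniformity in $m$.

\begin{lem}\label{L:uniform}
It is enough to prove that $D(\R,T,1)=|\Sigma(\R,T)^{\Fr}|$ for large $T$, for every curve and every $\Fr$-stable datum.
\end{lem}

\begin{proof}
Applied to $X\otimes\fqm$, this gives the equality of Theorem~\ref{T:count} for $T$ beyond a bound depending on $m$. It remains to see that both sides are quasi-polynomials in $T$ beyond a bound independent of $m$. The number of integer points in a finite set defined by linear inequalities and congruences involving $T$ is eventually a quasi-polynomial in $T$ \cite{W}. So it suffices to write each side as a linear combination, with coefficients depending on $m$, of finitely many such functions which do not depend on $m$.

For $D(\R,T,m)$, call two polygons equivalent if they differ by twists at gaps larger than $\max(\gamma,0)$, as in 2.1, and by an overall twist. There are finitely many classes, and the multiplicity of $\tau_\R$ in the functions on a stratum depends only on the class. So the left side is a combination of the numbers of polygons below $p$ in each class.

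For the right side, describe states by $(y,\sigma_1,\dots,\sigma_t)$ as above and average over $w\in\Sym_t$. We obtain a combination of the numbers of $y$ fixed by $w\Fr^m$ with given $\R_{\sigma_i}$. These depend on $m$ only through the action of $\Fr^m$ on finitely many eigenvalues.
\end{proof}

\section{An index for truncation operators}

\paragraph{\textbf{4.1.}} A \emph{position} of length $r$ is a sequence $y=((n_1,d_1),\dots,(n_r,d_r))$ in $\Z_{>0}\times\Z$ with sum $(n,d)$. A \emph{scattering space} is a Hilbert direct sum $\cS=\bigoplus_y\cS_y$ of spaces of bounded finite dimension, with an action of $\Sym_r$ on the part of length $r$, for each $r$, which has the following property. The transposition $s_j$ maps $\cS_y$ into the sum over $i\in\Z$ of the spaces at the positions obtained by the replacement
\begin{equation}\label{E:scatter}
(n_j,d_j),(n_{j+1},d_{j+1})\ \longmapsto\ (n_{j+1},d_{j+1}-i),(n_j,d_j+i),
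\end{equation}
and the $i$th component has norm at most $C2^{-\epsilon|i|}$. The action need not be unitary. From now on $C$ and $\epsilon$ denote positive constants, independent of $T$, which may change from line to line. The component of any $w\in\Sym_r$ from $y$ to $y'$ has norm at most $C2^{-\epsilon|y'-wy|}$, where $|\cdot|$ is the $\ell^1$-norm.

For $J\subset\{1,\dots,r\}$ put $n_J=\sum_{i\in J}n_i$ and
$$\phi_y(J)=\sum_{i\in J}d_i-p(n_J),\qquad\ex(y)=\max_J\phi_y(J)\geq0.$$
The function $\phi_y$ vanishes on the empty set and on the whole set. It is \emph{supermodular}:
\begin{equation}\label{E:super}
\phi_y(J\cup J')+\phi_y(J\cap J')-\phi_y(J)-\phi_y(J')=2T\,n_{J\setminus J'}\,n_{J'\setminus J}\geq0.
\end{equation}
There are at most $C(T+L)^n$ positions with $\ex(y)\leq L$.

Let $\theta_j$ be the projection onto the positions with $\phi_y(\{1,\dots,j\})>0$. It commutes with $\Sym_j\times\Sym_{r-j}$. So we may define $\theta_J=w\theta_jw^{-1}$ for $J=w\{1,\dots,j\}$. The idempotents attached to a chain of subsets commute. We set
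$$\Lambda=\sum_{\cC}(-1)^{|\cC|}\prod_{J\in\cC}\theta_J,$$
where $\cC$ runs over all chains of nonempty proper subsets of $\{1,\dots,r\}$, including the empty chain. The operator $\Lambda$ commutes with $\Sym_r$. For a unit vector $\varphi\in\cS_y$, the decay of the components of $w^{-1}$ gives
\begin{equation}\label{E:theta}
\|\theta_J\varphi-1_{\phi_y(J)>0}\,\varphi\|\leq C2^{-\epsilon|\phi_y(J)|}.
\end{equation}

\begin{lem}\label{L:contract}
Let $\phi$ be supermodular on an interval $[J_0,J_1]$ of subsets, and let $h\geq\max(\phi(J_0),\phi(J_1))$. If the poset $\{J\;|\;\phi(J)>h\}$ is nonempty, then the sum of $(-1)^{|\cC|}$ over its chains is zero.
\end{lem}

\begin{proof}
Let $J^*$ maximize $\phi$. Then $\phi(J\cup J^*)\geq\phi(J)$ for all $J$, so $J\mapsto J\cup J^*$ maps the poset to itself. The inclusions $J\subset J\cup J^*\supset J^*$ show that it is contractible.
\end{proof}

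\begin{lem}\label{L:local}
\textup{i)} For a unit vector $\varphi\in\cS_y$ we have $\|\Lambda\varphi\|\leq C2^{-\epsilon\ex(y)}$.

\textup{ii)} If $\ex(y)<T/2$, the nonempty proper subsets with $\phi_y(J)\geq-T/4$ form a chain $\cC(y)$. If $y'$ has the same ranks as $y$ and $|y'-y|\leq T/8$, then
$$\Big\|\Big(\Lambda-\prod_{J\in\cC(y)}(1-\theta_J)\Big)\varphi\Big\|\leq C2^{-\epsilon T}$$
for every unit vector $\varphi\in\cS_{y'}$.
\end{lem}

\begin{proof}
i) We may assume that $\ex(y)>0$. Put $h=\ex(y)/3r$ and $\phi=\phi_y$. By (\ref{E:theta}), at the cost of an error $C2^{-\epsilon h}$ we may replace $\theta_J$ by $1$ if $\phi(J)>h$ and by $0$ if $\phi(J)<-h$. Group the remaining terms according to the subchain on which $|\phi|\leq h$. Complete this subchain to $\emptyset=J_0\subset J_1\subset\dots\subset J_t=\{1,\dots,r\}$. Its coefficient is a product, over the intervals $[J_i,J_{i+1}]$, of sums as in Lemma~\ref{L:contract}. So it is enough to find one interval in which $\phi$ exceeds $h$.

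Let $\phi(J)=\ex(y)$ and $J_i'=(J\cap J_{i+1})\cup J_i$. By (\ref{E:super}),
$$\phi(J\cap J_{i+1})-\phi(J\cap J_i)\leq\phi(J'_i)-\phi(J_i)\leq\phi(J_i')+h.$$
Summing over $i$ gives $3rh\leq\sum_i(\phi(J_i')+h)$. Hence $\phi(J_i')>h$ for some $i$.

ii) If two such subsets were not nested, (\ref{E:super}) would give $2\ex(y)\geq2T-T/2$. Every proper nonempty $J\notin\cC(y)$ has $\phi_{y'}(J)<-T/8$. By (\ref{E:theta}), the chains containing such a $J$ contribute at most $C2^{-\epsilon T}$.
\end{proof}

\begin{prop}\label{P:almost}
The operator $\Lambda$ is compact, and $\|\Lambda^2-\Lambda\|\leq C2^{-\epsilon T}$.
\end{prop}

\begin{proof}
Compactness follows from Lemma~\ref{L:local} i). Let $\varphi\in\cS_y$ be a unit vector. If $\ex(y)\geq T/2$, then $\|(\Lambda^2-\Lambda)\varphi\|\leq C2^{-\epsilon\ex(y)}$. Otherwise let $Q$ be the idempotent $\prod_{J\in\cC(y)}(1-\theta_J)$. Up to $C2^{-\epsilon T}$, the vector $Q\varphi$ is supported within distance $T/8$ of $y$. By Lemma~\ref{L:local} ii), the vectors $\Lambda^2\varphi$, $\Lambda Q\varphi$, $Q^2\varphi=Q\varphi$ and $\Lambda\varphi$ agree up to $C2^{-\epsilon T}$. Now sum over $y$.
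\end{proof}

\paragraph{\textbf{4.2.}} Let $T$ be large enough that $\|\Lambda^2-\Lambda\|<1/4$. Then the spectrum of $\Lambda$ avoids the line $\mathrm{Re}=1/2$. If $\Theta$ is a bounded idempotent commuting with $\Lambda$, let $\ind_T(\Theta)$ be the rank of the spectral projection of $\Lambda\Theta$ for the half-plane $\mathrm{Re}>1/2$. It is finite.

Suppose that the action of the symmetric groups and the idempotent $\Theta$ vary norm-continuously over $[0,1]$, with uniform constants in (\ref{E:scatter}). Then the spectral projection varies continuously. Hence \emph{$\ind_T(\Theta)$ is constant in the family, for all large $T$.}

\section{Eisenstein series and truncation}

\paragraph{\textbf{5.1.}} Let $\mathbf D_{n,d}\subset L^2(\B_{n,d})$ be the span of the restrictions of the discrete automorphic forms. It is finite-dimensional. For a position $y$, let $\cS_y$ be the representation of $\Gamma$ parabolically induced from $\bigotimes_i\mathbf D_{n_i,d_i}$. We view it as a space of functions on $M(K)N_P(\A)\backslash GL_n(\A)/\KK$, normalized by $\delta_P^{1/2}$, where $P$ has blocks $n_1,\dots,n_r$. Fourier series in the $d_i$ turn the elements of $\cS=\bigoplus_y\cS_y$ into families of induced forms. The parameter is the twist by $\prod_iz_i^{\deg_i}$, with $\zz=(z_i)$ in the compact torus. We use the following facts; see \cite[Ch.~IV, VI]{MW2}, \cite[Ch.~VI]{L1} and, for (E3), \cite{BL}.

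\begin{enumerate}
\item[(E1)] The intertwining operators and the Eisenstein series $E(\varphi,\zz)$ are rational in $\zz$ and holomorphic on a fixed neighbourhood of the compact torus. There the intertwining operators are unitary and satisfy the Coxeter relations. Their Laurent expansions thus make $\cS$ a scattering space.
\item[(E2)] Integration of Eisenstein series over the compact torus gives a bounded map $\EE:\cS\to\HH$. After rescaling by a constant in each length $r$, its adjoint $\EE^*$ is a unitary isomorphism from $\HH$ onto the invariants of the symmetric groups in $\cS$.
\item[(E3)] The constant term of $E(\varphi,\zz)$ along a standard parabolic subgroup $P$ is a sum indexed by the ways of distributing each $n_i$ among the blocks of $P$. Each term is an Eisenstein series for $P$, built from an intertwining operator applied to a constant term of $\varphi$.
\end{enumerate}

Let $\Theta_\R$ be the product of the symmetrizer with a primitive idempotent of $\C[\Gamma]$ attached to $\tau_\R$.

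\begin{prop}\label{P:compare}
We have $\|\Lambda\EE^*-\EE^*P_T\|\to0$ as $T\to\infty$. In particular $D(\R,T,1)=\ind_T(\Theta_\R)$ for large $T$.
\end{prop}

Let $\delta_x\in\HH$ be the positive unit vector supported at $x$. We first locate $\EE^*\delta_x$.

\begin{lem}\label{L:cluster}
Let $G>\max(\gamma,0)$ and $0\leq\Delta<G\leq L$. Suppose that every gap of $x$ lies in $[0,\Delta]$ or in $(G,L]$. Cut the Harder-Narasimhan filtration of $x$ at the gaps larger than $G$, and call the pieces blocks. Then $\EE^*\delta_x=\sum_ww\,\xi_w+\xi'$, where $w$ runs over permutations and
$$\|\xi'\|\leq C(1+L)^C2^{C\Delta-\epsilon G}.$$
Each $\xi_w$ is supported on positions $y$ obtained by subdividing the classes of the blocks, in order. Its component at $y$ has norm at most $C2^{C\Delta-\epsilon\rho(y)}$. Here $\rho(y)=\sum_i|d_i-n_i\mu_i|$, and $\mu_i$ is the slope of the block containing the $i$th entry.
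\end{lem}

\begin{proof}
We use an elementary fact. If a sequence $(u_j)$ is annihilated by a monic polynomial of degree $h$ in the shift, whose roots have modulus at most $\lambda>0$, then
\begin{equation}\label{E:rec}
|u_j|\leq C_{h,\lambda}(1+j)^h\lambda^j\max_{i<h}|u_i|.
\end{equation}
Let $\varphi$ run over a finite basis of induced forms. By (\ref{E:split}) and (E3), on each cone of 2.1 the function $E(\varphi,\zz)$ satisfies such a recurrence in each variable $j_i$. The roots are bounded for $\zz$ in a compact neighbourhood of the torus. Hence, for such $\zz$ and for all $x'$ of slope in $[0,1)$,
\begin{equation}\label{E:growth}
|E(\varphi,\zz)(x')|\leq C2^{C\sum_ig_i(x')}.
\end{equation}
The same holds in lower rank.

Let $P$ be the parabolic subgroup defined by the blocks. If $P=GL_n$, take $\xi'=0$ and pass to the last paragraph. Otherwise write $x=x^0(\jj)$, where the gaps of $x^0$ between blocks are as small as 2.1 allows. Then $G-C\leq j_i\leq L$. For $\zz$ in the compact torus put
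$$u(\jj')=(\delta_P^{-1/2}E(\varphi,\zz))(x^0(\jj')).$$
By Riemann-Roch, $|\Aut x|/|\Aut x_M|$ is a constant multiple of $\delta_P(x_M)$. So, up to a bounded factor, the coordinates of $\EE^*\delta_x$ are the conjugate Fourier coefficients of $u(\jj)$ as a function of $\zz$.

Let $u_0$ be the part of $u$ given by those terms of (E3) in which no $n_i$ is split. These terms are holomorphic near the torus and have unitary exponents. Every other term involves a proper constant term of a square integrable form. By Langlands' criterion \cite[I.4.11]{MW2}, the real parts of its exponents are nonzero negative combinations of roots of $N_P$. Thus $u-u_0$ satisfies a recurrence in each variable with roots of modulus at most $1$. It also satisfies a recurrence in the direction $(1,\dots,1)$ with roots of modulus at most some fixed $\lambda<1$. This holds for generic $\zz$, hence for all $\zz$ in the torus by continuity. The initial values are at most $C2^{C\Delta}$ by (\ref{E:growth}). Applying (\ref{E:rec}) first in each variable and then along $(1,\dots,1)$ gives
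$$|u(\jj)-u_0(\jj)|\leq C(1+L)^C2^{C\Delta-\epsilon G}.$$
By Parseval's identity this bounds the contribution $\xi'$ of $u-u_0$.

The contribution of $u_0$ is $\sum_ww\,\xi_w$, where the coordinates of $\xi_w$ are Fourier coefficients of Eisenstein series for $P$ evaluated at $x_M$. These are induced from products of Eisenstein series for the blocks, so they preserve the rank and degree of each block. Twist each block so that its slope lies in $[0,1)$. The required bound then follows from (\ref{E:growth}) and Cauchy's estimates.
\end{proof}

\noindent\textit{Proof of Proposition~\ref{P:compare}.} For $x\in\B$ put $\ex(x)=\max_i(p_x(i)-p(i))\geq0$, the maximum being over integers, and $L=T+\ex(x)$. The gaps of $x$ are at most $CL$. There are at most $CL^n$ points with a given bound on $L$. So it is enough to show that
\begin{equation}\label{E:goal}
\|\Lambda\EE^*\delta_x-1_{\ex(x)=0}\,\EE^*\delta_x\|\leq C2^{-\epsilon L}.
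\end{equation}

Fix a small $\delta>0$. One of the $n$ intervals $(\delta^{j+1}L,\delta^jL]$, $1\leq j\leq n$, contains no gap of $x$. Apply Lemma~\ref{L:cluster} with $G=\delta^jL$ and $\Delta=\delta G$. If $\delta$ is small enough we may discard $\xi'$ and the components with $\rho(y)>G$, at the cost of an error $C2^{-\epsilon L}$. The other components have norm at most $C2^{C\delta L}$. As $\Lambda$ commutes with permutations, it remains to evaluate $\Lambda$ on $\cS_y$ when $\rho(y)\leq G$, with an error $C2^{-\epsilon L}$ whose rate $\epsilon$ is independent of $\delta$.

Let $\bar p$ be the function which is linear on each block and agrees with $p_x$ at the ends of blocks. It is concave and $\bar p\leq p_x\leq\bar p+n^2\Delta$. We have $\sum_{i\in J}d_i\leq\bar p(n_J)+G$ for every $J$. Also $\bar p-p$ attains its maximum at the end of a block. Therefore
$$\ex(x)-n^2\Delta\leq\ex(y)\leq\ex(x)+G.$$
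If $\ex(x)\geq T/4$, then $\ex(y)\geq L/10$, and (\ref{E:goal}) follows from Lemma~\ref{L:local} i).

Suppose that $\ex(x)<T/4$. Then $G\leq2\delta T$ and $\ex(y)<T/2$. Let $J\in\cC(y)$, $i\in J$ and $i'\notin J$. Removing $i$ from $J$, or adding $i'$, raises $\phi_y$ by at most $3T/4$. With $\mu=d/n+T(n-2n_J)$, this gives
$$d_i/n_i\geq\mu+T/4,\qquad d_{i'}/n_{i'}\leq\mu-T/4.$$
Hence $\mu_i>\mu_{i'}$, and $J$ is the union of the first few blocks. So $\theta_J$ is one of the diagonal projections $\theta_j$, and $\phi_y(J)=p_x(n_J)-p(n_J)$. By Lemma~\ref{L:local} ii), up to the allowed error, $\Lambda$ acts on $\cS_y$ by $1$ if $p_x\leq p$ at all ends of blocks, and by $0$ otherwise. Finally, if $\ex(x)>0$, then the gap at an integer where $p_x-p$ is maximal is at least $2T>G$, so this integer is the end of a block. This proves (\ref{E:goal}).

By (E2), the restriction of $\Lambda$ to the invariants is close in norm to an orthogonal projection with image isomorphic to $\HH^{\leq T}$. All maps commute with $\Gamma$, and the second assertion follows. \qed

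\section{The crystal limit}

\paragraph{\textbf{6.1.}} By \cite{MW1}, the discrete automorphic representations are the Speh representations $u(\pi,k)$ with $\pi$ cuspidal, and they occur with multiplicity one. By \cite{L2}, a unitary $\pi$ is tempered and corresponds to an irreducible pure Weil sheaf, compatibly with the local correspondence at every place. If $\pi^{\KK}\neq0$, the restriction of this sheaf to $\overline U$ is the sum of the members of a finite $\Fr$-orbit of irreducible local systems. The orbit determines $\pi$ up to a twist by $z^{\deg}$.

Thus the twist classes of discrete representations with a $\KK$-fixed vector correspond to the finite $\Fr$-orbits $o$ of pairs $(\sigma,k)$. Finitely many of them have rank at most $n$. Choose a unitary representative $\Pi_o$ of each class. If $l=|o|$, the twists fixing $\Pi_o$ are the $l$th roots of unity. Fix a primitive one $\zeta=\zeta_o$, and let $A_o$ be the operator of multiplication by $\zeta^{\deg}$ on $\Pi_o^{\KK}$. Restriction to degree $d$ identifies the $\zeta^d$-eigenspace of $A_o$ with the $o$-part of the discrete spectrum in that degree.

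\vspace{.1in}

\paragraph{\textbf{6.2.}} Let $\cc$ be an $\Fr$-orbit of eigenvalues, of size $e=e_\cc$, lying over $s\in S$. It corresponds to a twist class of supercuspidal representations of level zero at $s$. The theory of types \cite{BK1}, \cite{BK2}, \cite{SZ} identifies representations of level zero with modules over tensor products of affine Hecke algebras, with parameter $q^e$ for $\cc$. We compose this with quantum affine Schur-Weyl duality \cite{CP}, normalized so that Steinberg representations go to symmetric powers. The result is an exact functor $\cW$ from representations of level zero, in ranks at most $n$, to modules over $\bigotimes_\cc U_{v_\cc}(\widehat{\mathfrak{sl}}_{n+1})$, where $v_\cc=q^{-e/2}$. It has the following properties.

\begin{enumerate}
\item[(W1)] It takes parabolic induction to the tensor product. In the compact picture, a twist by $z^{\deg}$ does not change the underlying spaces, and multiplies the spectral parameters at $\cc$ by $z^e$.
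\item[(W2)] The multiplicity space of $\tau_\R$ in the $\KK$-fixed vectors is the space of $\mathfrak{gl}_{n+1}$-highest weight vectors of weight $\R(c)$ at each $\cc\ni c$.
\item[(W3)] If $\rho$ is a unitary supercuspidal representation in the class $\cc$, then $u(St_a(\rho),k)$ goes to $W^{k,a}(t)$ at $\cc$, with $|t|=1$.
\end{enumerate}

Choose a member $c$ in each $\cc$. By 6.1, $\cW(o):=\cW(\bigotimes_{s\in S}\Pi_{o,s})$ is at $\cc$ a tensor product of Kirillov-Reshetikhin modules with labels $\mathbf m_c(o)$ and parameters of modulus one. We call the product of the highest weight vectors the \emph{top line}, and the corresponding representation of $\Gamma$ the \emph{top type}.

Consider the intertwining operator from $\Pi_oz_1^{\deg}\times\Pi_{o'}z_2^{\deg}$ to the product in the opposite order. It depends on $z=z_2/z_1$ and is given by its defining integral for small $z$. Its coefficient of $z^i$ is the $i$th component in (\ref{E:scatter}). The products are irreducible for generic $z$, so under $\cW$ the operator becomes
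\begin{equation}\label{E:M}
f_{o,o'}(z)\bigotimes_\cc\check R_\cc(z^e).
\end{equation}
Here $\check R_\cc$ is the product of the $R$-matrices exchanging the two groups of factors, and $f_{o,o'}$ is the eigenvalue on the top line. It has no zero or pole on the unit circle, and $f_{o',o}(z^{-1})f_{o,o'}(z)=1$.

In the same way, $A_o$ is an isomorphism $\Pi_o\zeta^{\deg}\to\Pi_o$. Multiplying the parameters of $\cW(o)$ at $\cc$ by $\zeta^e$ therefore only permutes its factors, and
\begin{equation}\label{E:A}
A_o=\zeta^{\kappa_o}\bigotimes_\cc\check R_{\cc,o},
\end{equation}
where $\check R_{\cc,o}$ is the $R$-matrix of this permutation and $\zeta^{\kappa_o}$ is the eigenvalue on the top line. The relation between (\ref{E:M}) and (\ref{E:A}) on top lines shows that $f_{o,o'}(\zeta z)=f_{o,o'}(z)$ for $\zeta=\zeta_o$ and $\zeta=\zeta_{o'}$.

We now compute the two scalars. The pairing $\langle\alpha,\alpha'\rangle$ does not involve $u$, so it makes sense for members of orbits.

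\begin{lem}\label{L:winding}
The winding number of $f_{o,o'}$ along the unit circle is $\sum_{\alpha\in o,\,\alpha'\in o'}\langle\alpha,\alpha'\rangle$. Moreover $f_{o,o}(1)=-1$.
\end{lem}

\begin{proof}
Write $\Pi_o=u(\pi,k)$ and $\Pi_{o'}=u(\pi',k')$. Below $j$ runs from $|k-k'|/2$ to $(k+k')/2-1$ in steps of one. Let $\varrho$ be the Weil sheaf on $U$, pure of weight zero, attached to $\pi\times\pi'^\vee$. Let $L_!(z)$ and $L_*(z)$ be the products $\prod_i\det(1-z\Fr\,|\,H^i)^{(-1)^{i+1}}$ for $H_c^*(\overline U,\varrho)$ and $H^*(\overline U,\varrho)$ respectively. By the Gindikin-Karpelevich formula, the places outside $S$ contribute $\prod_jL_!(q^jz)/L_!(q^{-j-1}z)$ to $f_{o,o'}$, up to a positive constant.

At $s\in S$, first consider $u(\rho,k)\times u(\rho',k')$ with $\rho,\rho'$ supercuspidal of level zero. If they lie in different classes, the intertwining operator is independent of $z$. If they lie in the same class $\cc$, it is a constant multiple of the standard operator of the affine Hecke algebra, acting on a product of two fundamental modules. Let $(1-\beta z^e)^{-1}$ be the $L$-factor of $\rho\times\rho'^\vee$, and put $Z=\beta z^e$ and $Q=q^e$. On the lowest component the standard operator is $\prod_j(1-Q^{-j-1}Z)/(1-Q^jZ)$, by Gindikin-Karpelevich. The ratio of the top eigenvalue to this one is $\prod_j(Z-Q^{-j-1})/(1-Q^{-j-1}Z)$, by \cite{DO}. So the top eigenvalue is a constant times
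$$\prod_j\frac{1-Q^{j+1}Z}{1-Q^jZ}.$$

In general, $u(\pi_s,k)$ is the subquotient containing the top line in the product of the $u(\rho,k)$, where $\rho$ runs over the supercuspidal support of $\pi_s$. So the top eigenvalue is the product of the above expressions over all pairs $(\rho,\rho')$. It is a constant times $\prod_jQ_s(q^{j+1}z)/Q_s(q^jz)$, where $Q_s(z)$ is $\det(1-z\Fr)$ on the part of $\varrho$ above $s$ on which inertia acts unipotently. The quotient $Q_s(qz)/Q_s(z)$ is the Euler factor at $s$ of the derived direct image of $\varrho$ on $X$. Hence
\begin{equation}\label{E:f}
f_{o,o'}(z)=f_{o,o'}(0)\prod_j\frac{L_*(q^jz)}{L_!(q^{-j-1}z)}.
\end{equation}

By \cite{D1}, $H^i$ has weights at least $i$ and $H^i_c$ has weights at most $i$. So the zeros and poles of the numerators lie inside the unit circle, and those of the denominators lie outside. The only exceptions come from $H^0$ and $H^2_c$ when $j=0$, and they cancel each other. Since $\varrho$ is tame, its Euler characteristic on $\overline U$ is $-\gamma\rk\varrho$. The winding number is therefore $\gamma\min(k,k')\rk\varrho$, plus $\dim H^0(\overline U,\varrho)$ if $k=k'$. This is the first assertion.

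Now let $o=o'$, so that $j=0,\dots,k-1$. Write $C_k=f_{o,o}(0)$. Up to a positive factor, $C_k$ is the top eigenvalue of the Harish-Chandra intertwining operator of the finite group $\Gamma$. Factor it over pairs as above. The factors of $(\rho,\rho')$ and $(\rho',\rho)$ come from adjoint operators, so their product is positive. The factor of $(\rho,\rho)$ comes from $k^2$ elementary self-adjoint operators. Each is the same real multiple of the braiding of $U_v(\mathfrak{gl}_{n+1})$, and the braiding acts on the square of a highest weight vector by a positive number. As $k^2\equiv k$ modulo $2$, we get $C_k/C_1^k>0$.

Poincar\'e duality gives $L_*(z)=\varepsilon z^hL_!(1/qz)$ for some constant $\varepsilon$ and integer $h$. So at $z=1$ the $j$th factor of (\ref{E:f}) equals $\varepsilon q^{jh}$ if $j>0$. It equals $-\varepsilon$ if $j=0$, because $L_!$ has a simple pole at $1/q$. For $k=1$ we have $f_{o,o}(1)=-1$ by the argument of \cite{KS}: the Whittaker coefficient of the Eisenstein series has a simple zero at $z=1$ and is invariant under the functional equation. Hence $C_1\varepsilon>0$, and $f_{o,o}(1)<0$ for every $k$. Finally $f_{o,o}(1)^2=1$.
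\end{proof}

\begin{lem}\label{L:offset}
We have $\kappa_o\equiv\sum_{\{\alpha,\alpha'\}\subset o}\langle\alpha,\alpha'\rangle$ modulo $l=|o|$.
\end{lem}

\begin{proof}
Let $\Pi_o=u(\pi,k)$, where $\pi$ has rank $h=l\rk\sigma$. The right side is $k\gamma\binom l2(\rk\sigma)^2$, which is congruent to $k\gamma\binom h2$.

Suppose that $k=1$. The top type is the generic constituent of $\pi^\KK$. At $s\in S$, the Whittaker functional for an additive character of conductor $\mathfrak p_s$ does not vanish on it. Indeed, for a representation induced from supercuspidals the Jacquet integral reduces to its analogue over $\mathbb F_s$, and the general case follows by exactness. At $v\notin S$, the Whittaker functional for a character of conductor $\mathcal O_v$ does not vanish on the spherical vector. These characters are conjugate to the components of a global one by a diagonal element of degree $\pm\gamma\binom h2$. So some form in the top type is nonzero in that degree. Hence $\kappa_o\equiv\gamma\binom h2$, the sign being irrelevant since $l$ divides $h$.

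For general $k$, the constant term along $GL_h^k$ gives a map $\Pi_o^\KK\to(\pi^\KK)^{\otimes k}$ which commutes with multiplication by $\zeta^{\deg}$. It is onto, by Jacquet's lemma at the places of $S$. Let $h_c$ be the multiplicity of the eigenvalue $c$ in $\pi$. A constituent of $\Pi_o^\KK$ whose image contains the $k$th power of the generic type must contain the weight $(h_c^k)$ at each $\cc$. This is the highest weight of $\cW(o)$, so that constituent is the top type. Hence $\kappa_o\equiv k\gamma\binom h2$.
\end{proof}

\paragraph{\textbf{6.3.}} \textit{Proof of Theorem~\ref{T:count}.} For a position $y$ let
$$\widetilde\cS_y=\bigoplus_{\oo}\cW(o_1)\otimes\dots\otimes\cW(o_r),$$
the sum being over sequences of orbits with $\rk\Pi_{o_j}=n_j$. The Laurent expansions of the operators (\ref{E:M}) make $\widetilde\cS$ a scattering space. Let $\Theta$ be the product of three commuting idempotents: the symmetrizer, the projection onto the highest weight vectors of weight $\R$, and the projection onto the vectors on which each $A_{o_j}$ acts by $\zeta_{o_j}^{d_j}$. By 6.1 and (W2), the images of $\Theta$ and $\Theta_\R$ are isomorphic, compatibly with $\Lambda$. By Proposition~\ref{P:compare}, $D(\R,T,1)=\ind_T(\Theta)$ for large $T$.

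\vspace{.05in}

\emph{The deformation.} Near the unit circle write $f_{o,o'}(z)=C_{o,o'}z^{a_{o,o'}}\exp h_{o,o'}(z)$, where $a_{o,o'}$ is the winding number and $h_{o,o'}$ is a Laurent series without constant term. Then $h_{o',o}(z^{-1})=-h_{o,o'}(z)$. In particular $h_{o,o}(1)=0$, so $C_{o,o}=-1$ by Lemma~\ref{L:winding}.

For $\lambda\in[0,1]$, replace $h_{o,o'}$ by $\lambda h_{o,o'}$ and $v_\cc$ by $\lambda v_\cc$ in (\ref{E:M}) and (\ref{E:A}), keeping the spectral parameters and the $\kappa_o$. By (R1) we still have an action of the symmetric groups. It still permutes the operators $\zeta_{o_j}^{-d_j}A_{o_j}$, which still have finite order, because the deformed scalars are still invariant under $\zeta_o$ and $\zeta_{o'}$. The projection onto highest weight vectors is continuous down to $\lambda=0$, where it projects onto the highest weight elements of the crystal. By (R2) and 4.2, we may compute $\ind_T(\Theta)$ at $\lambda=0$.

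\vspace{.05in}

\emph{The operators $A_o$ at $\lambda=0$.} Let $b$ be a crystal element of a tensor product with parameters $t_i$. By (R3) and (\ref{E:eta}), every $R$-matrix sends the vector $\prod_it_i^{-\eta_i(b)}\,b$ to the vector of the same form in the target, up to sign. For a permutation which preserves labels, the crystal element is unchanged and the sign is $+$, by 3.1. In the source of $A_{o_j}$, the parameters of the factors of $\cW(o_j)$ at $\cc$ are multiplied by $\zeta_{o_j}^e$. Hence $A_{o_j}$ is diagonal, and it acts on $b=(b_\cc)$ by $\zeta_{o_j}$ to the power
\begin{equation}\label{E:exponent}
\kappa_{o_j}+\sum_\cc e_\cc\sum_i\eta_i(b_\cc),
\end{equation}
where $i$ runs over the factors of $\cW(o_j)$ at $\cc$.

Put $b_c=b_\cc$ for all $c\in\cc$. Given integers $u_1,\dots,u_r$, attach to each $j$ the segments $o_j\times\{u_j\}$. For $J\subset\{1,\dots,r\}$ define $\deg J$ by (\ref{E:deg}) applied to the segments attached to $J$, counted with repetitions. The sum $\sum_{\alpha\in o_i,\alpha'\in o_j}\langle\alpha,\alpha'\rangle$ is divisible by $|o_j|$, by Frobenius invariance. So by Lemma~\ref{L:offset}, the exponent (\ref{E:exponent}) is congruent modulo $|o_j|$ to $\deg\{1,\dots,j\}-\deg\{1,\dots,j-1\}$. This difference increases by $|o_j|$ when $u_j$ increases by one. Thus the image of the last two idempotents in $\Theta$ has a basis indexed by the triples $(\oo,\mathbf u,b)$ with $b$ of highest weight $\R$ and $\deg\{1,\dots,r\}=d$. The position of a basis vector is given by
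\begin{equation}\label{E:pos}
d_1+\dots+d_j=\deg\{1,\dots,j\}.
\end{equation}

\vspace{.05in}

\emph{The symmetric groups at $\lambda=0$.} The operator (\ref{E:M}) is now monomial. By Lemma~\ref{L:winding} and (\ref{E:eta}), its exponent on $(\oo,\mathbf u,b)$ for the transposition $s_j$ is
$$\deg(J\cup\{j,j+1\})+\deg J-\deg(J\cup\{j\})-\deg(J\cup\{j+1\}),$$
where $J=\{1,\dots,j-1\}$. Comparing (\ref{E:scatter}) with (\ref{E:pos}), we see that $\Sym_r$ permutes the pairs $(o_j,u_j)$ and keeps $b$, up to nonzero scalars. A transposition of two equal pairs acts by $-1$. Indeed it is conjugate to an adjacent one, and (\ref{E:M}) equals $-1$ at $z=1$ when $o=o'$. So the image of $\Theta$ has a basis indexed by $b$ and by a \emph{set} of distinct pairs $(o_j,u_j)$. These are exactly the $\Fr$-fixed states of type $\R$ and degree $d$.

\vspace{.05in}

\emph{The operator $\Lambda$ at $\lambda=0$.} Each $\theta_J$ is diagonal, with eigenvalue $1$ or $0$ according as $\phi(J)=\deg J-p(\rk J)$ is positive or not. The terms in (\ref{E:deg}) other than $\sum u$ are bounded. So for large $T$, by (\ref{E:super}), $\phi$ is supermodular on all subsets of $\Omega$, for every state $(\Omega,b)$. By Lemma~\ref{L:contract}, $\Lambda$ acts on the basis vector of an $\Fr$-fixed state by $1$ if $\phi\leq0$ on all $\Fr$-stable subsets of $\Omega$, and by $0$ otherwise. The subsets which maximize a supermodular function are closed under union, and $\phi$ is $\Fr$-invariant. Hence the largest of them is $\Fr$-stable, and the condition holds if and only if $\phi\leq0$ on all subsets.

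Therefore $\ind_T(\Theta)=|\Sigma(\R,T)^\Fr|$ for large $T$. By Lemma~\ref{L:uniform} this proves Theorem~\ref{T:count}, and with it Theorem~\ref{T:main}. \qed

\vspace{.15in}

\addtocounter{theo}{1}
\paragraph{\textbf{Remark \thetheo.}} Together with (\ref{E:tri}), Theorem~\ref{T:count} is a recursion which determines $N(\R,m)$ from finite sums over vector bundles. Take $X=\mathbb P^1$, four rational points, $n=2$, $d=1$, and let $\R$ be regular unipotent at each point. Then $\tau_\R$ is the product of four Steinberg representations. The bundle $\mathcal O(j)\oplus\mathcal O(1-j)$ contributes $q+2$ for $j=1$, and $1$ for $2\leq j\leq T$. So $D(\R,T,1)=q+T+1$. The states in $\Sigma'$ consist of two segments on the trivial local system, with $u_1>u_2$, $u_1+u_2+3=1$ and $u_1\leq T$. There are $T+1$ of them. Hence $N(\R,1)=q$, in agreement with \cite{DF}.

\vspace{.1in}

\addtocounter{theo}{1}
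\paragraph{\textbf{Remark \thetheo.}} Segments with $k>1$ account for the residual spectrum. Take $X=\mathbb P^1$, $S=\emptyset$, $n=3$ and $d=0$. The states with three segments correspond to the bundles $\mathcal O(u_1)\oplus\mathcal O(u_2-1)\oplus\mathcal O(u_3-2)$ with $u_1>u_2>u_3$, that is, to the bundles whose two gaps are at least $2$. There are $4T$ other bundles with polygon below $p$. They are matched by $4T-1$ states with segments of lengths $k=1$ and $k=2$, and by one state with $k=3$.

\end{document}
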